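\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\renewcommand{\P}{\mathbb P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\ddc}{dd^c}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Eb}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\uo}{\underline\omega}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Unique ergodicity in the affine plane]{Unique ergodicity of polynomial vector fields in the affine plane}
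\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a polynomial vector field on $\C^2$ whose foliation of $\P^2$ has only hyperbolic singularities and has the line at infinity as its only invariant algebraic curve. Almost every vector field of a given degree $d\geq2$ is of this kind. Dinh and Sibony proved that the averages of the leaves escape to the line at infinity. We show that, with a different normalization, the averages of all affine leaves converge in $\C^2$ to the same current. Up to a factor, it is the only positive $\ddc$-closed current on $\C^2$ directed by the foliation. Its Fubini--Study mass in the ball of radius $r$ grows like $(\log r)^{1-\beta}$ for an explicit $\beta\in(1/2,1)$. The same exponent gives the exact speed of convergence in the theorem of Dinh and Sibony.
\end{abstract}

\maketitle

\section{Introduction}

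This article determines how the leaves of a generic polynomial vector field are distributed in $\C^2$. Let $\Fc$ be the foliation of $\P^2$ defined by a polynomial vector field of degree $d\geq2$ on $\C^2$ with isolated zeros. We assume throughout that
\begin{itemize}
\item[(H1)] every singular point of $\Fc$ in $\P^2$ is hyperbolic, that is, it has two nonzero eigenvalues whose ratio is not real;
\item[(H2)] the line at infinity $H$ is invariant, and no other irreducible algebraic curve is.
\end{itemize}
A $(1,1)$-current $T$ is \emph{directed} by $\Fc$ if $T\wedge\Omega=0$ for the local holomorphic $1$-forms $\Omega$ defining $\Fc$. Each leaf $L\subset\C^2$ has a universal covering $\phi:\D\to L$. Its averages are the Nevanlinna currents
\[
\langle T_r,\Theta\rangle:=\int_\D\log^+\frac r{|\zeta|}\;\phi^*\Theta,\qquad 0<r<1 .
\]

\begin{theorem}[Main Theorem]\label{T:main}
Assume {\rm(H1)} and {\rm(H2)}.
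\begin{enumerate}
\item There is a nonzero positive $\ddc$-closed $(1,1)$-current $T$ on $\C^2$ directed by $\Fc$, and it is unique up to a positive factor. It is not closed, and it gives no mass to any leaf.
\item For every leaf $L\subset\C^2$ and every universal covering $\phi:\D\to L$, there are numbers $m(r)>0$ such that $T_r/m(r)\to T$ weakly on $\C^2$ as $r\to1$.
\end{enumerate}
\end{theorem}

The uniqueness requires no growth condition at infinity. In fact the growth is dictated by the foliation. Let $o_0,\dots,o_d$ be the singular points on $H$, and let $\lambda_j$ be the eigenvalue at $o_j$ transverse to $H$ divided by the one tangent to $H$. Put $\theta_j:=\pi-|\arg\lambda_j|\in(0,\pi)$. We shall see that the equation
\begin{equation}\label{e:beta}
\sum_{j=0}^d|\Im\lambda_j|\cot(\beta\theta_j)=0
\end{equation}
has exactly one root $\beta$ in $(0,1]$, and that $1/2<\beta<1$. Let $\omega$ be the Fubini--Study form, and write $\|T_r\|:=\langle T_r,\omega\rangle$ and $\ell(r):=\log\frac1{1-r}$.

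\begin{theorem}\label{T:growth}
In the setting of Theorem \ref{T:main}:
\begin{enumerate}
\item $\int_{\|z\|<r}T\wedge\omega\approx(\log r)^{1-\beta}$ as $r\to\infty$;
\item $m(r)\approx\ell(r)^\beta$ and $\|T_r\|\approx\ell(r)$ as $r\to1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:speed}
For every leaf $L\subset\C^2$ and every smooth $(1,1)$-form $\Theta$ on $\P^2$,
\[
\frac{\langle T_r,\Theta\rangle}{\|T_r\|}=\int_H\Theta+O\big(\ell(r)^{\beta-1}\big)\qquad\text{as }r\to1 .
\]
There is a form $\Theta$ for which the error is $\approx\ell(r)^{\beta-1}$ for every such leaf.
\end{corollary}

For almost every vector field of degree $d\geq2$, conditions (H1) and (H2) hold, and by the theorem of Khudai-Verenov and Ilyashenko all affine leaves are dense; see \cite[\S25 and \S28]{IY}. This gives the following statement.

\begin{corollary}\label{C:generic}
For each $d\geq2$, the above results apply to Lebesgue almost every polynomial vector field of degree $d$, and $T$ then has support $\C^2$.
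\end{corollary}

Unique ergodicity for foliations of $\P^2$ with hyperbolic singularities and no invariant curve is due to Forn\ae ss and Sibony \cite{FS}. Dinh, Nguy\^en and Sibony \cite{DNS} extended it to compact K\"ahler surfaces. The Lyapunov exponent and the dimension of the resulting current are studied in \cite{N1,N2,DDK}. A generic polynomial vector field, however, leaves $H$ invariant. The closest earlier result is that of Dinh and Sibony \cite{DS}: under (H1) and (H2), the only directed positive $\ddc$-closed current of mass one on $\P^2$ is $[H]$, and $T_r/\|T_r\|\to[H]$. Lequen \cite{Le} proved an analogue for $\P^3$ with an invariant plane.

The limit in \cite{DS} vanishes on $\C^2$, although the leaves are typically dense there. This leaves open the problem of their distribution in the affine plane. To our knowledge, neither the uniqueness in Theorem \ref{T:main}, nor the convergence, nor the exact speed was known for any foliation of this class. The cohomological arguments of \cite{FS,DS,DNS} concern currents of finite mass, whereas the mass of $T$ is infinite. Our proof does not use the results of these papers.

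Our starting point is Nguy\^en's proof \cite{N3} that Lelong numbers vanish at weakly hyperbolic singularities. Near a singular point a leaf is parametrized by a convex polygon, its \emph{phase space}, and he estimates the Poisson kernel of this polygon by comparison with sectors and strips. We use this comparison in two opposite ways.

First, each phase space lies in a half-plane. As a result, during one excursion of the leafwise Brownian motion from a compact set, the holonomy expands by a factor $e^s$ with probability $O(1/s)$. Second, the sectors at $o_0,\dots,o_d$ are joined along $H$ like the pages of a book. Since $H^2>0$, this book behaves like a \emph{non-convex} sector, of aperture $\pi/\beta>\pi$. As a result, an excursion contracts the holonomy by a factor $e^{-s}$ with probability at least $cs^{-\beta}$. So contraction prevails along almost every path, on every leaf.

The passage from contraction to uniqueness follows the scheme of Deroin and Kleptsyn \cite{DK}, also used in \cite{Le}. For infinite invariant measures, a model is the critical affine recursion of Babillot, Bougerol and \'Elie \cite{BBE}. We also borrow the homogeneous barriers used by Varadhan and Williams \cite{VW} in a wedge, the correctors of homogenization theory, and coupling by reflection \cite{LR}.

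Section \ref{S:back} collects preliminaries. Section \ref{S:geom} constructs the barriers near $H$, and Section \ref{S:est} derives the main estimates from them. Theorem \ref{T:main} is proved in Section \ref{S:main}, and the other results in Section \ref{S:other}.

\smallskip
\noindent{\bf Notation.} We put $\ddc=\frac i\pi\partial\bar\partial$ and $\omega=\frac12\ddc\log(1+\|z\|^2)$. Positive constants $c,C$ may change from line to line. We write $A\lesssim B$ for $A\leq CB$, and $A\approx B$ for $A\lesssim B\lesssim A$. The singular set is $E$, and
\[
M:=\P^2\setminus E,\qquad V:=\C^2\setminus E .
\]

\section{Background}\label{S:back}

\subsection{Flow boxes and metrics}

By Poincar\'e's linearization theorem, each $o\in E$ has a chart $(x,u)\in(3\D)^2$ in which $\Fc$ is generated by
\[
Z=x\,\partial_x+\lambda u\,\partial_u,\qquad\lambda\notin\R .
\]
We take these charts disjoint, and relatively compact in $\C^2$ when $o\in\C^2$. At $o_j$ we arrange that $H=\{u=0\}$, so that $\lambda=\lambda_j$. The unit bidisc $\B_o$ is the \emph{singular flow box} at $o$. The phase space of $p=(x,u)\in\B_o\setminus\{0\}$ is
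\[
\Pi_p:=\{\zeta\in\C:\ (xe^\zeta,ue^{\lambda\zeta})\in\B_o\}.
\]
It is a half-plane if $xu=0$. Otherwise it is a sector of aperture $\pi-|\arg\lambda|$, and the leaf accumulates on both axes as one moves parallel to the two sides.

Fix a Hermitian metric $g$ on $M$ which equals $\|Z\|^{-2}(|dx|^2+|du|^2)$ on $(2\overline\D)^2\setminus\{0\}$ in each chart. There it is invariant under homotheties, and it induces $|d\zeta|^2$ on the leaves. The symbols $\nabla,\dv,\Delta,dA$ refer to the metric induced by $g$ on the leaves.

By compactness and homogeneity, $(M,g,\Fc)$ has bounded geometry. Precisely, every $p\in M$ has a holomorphic flow box
\begin{equation}\label{e:boxes}
\Psi_p:\D^2\to M,\qquad\Psi_p(0,0)=p,\qquad\text{with plaques }\Psi_p(\D\times\{y\}),
\end{equation}
such that $\Psi_p^*g$ is comparable to the Euclidean metric and bounded in $C^3$, uniformly in $p$. We choose $\Psi_p$ to depend measurably on $p$. In particular, the leaves are complete and have bounded curvature.

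The next two lemmas are essentially known; see \cite{Gl,LN} and \cite[\S28]{IY}. We include short proofs.

\begin{lemma}\label{L:Poincare}
All leaves are hyperbolic, and their Poincar\'e metric $g_P$ satisfies $\omega\lesssim g_P\lesssim g$.
\end{lemma}

\begin{proof}
The tangent bundle of $\Fc$ is $\mathcal O(1-d)$. It has a metric $g_0$ with $\ddc\log g_0=2(d-1)\omega$. Let $q>0$ be smooth on $M$ and equal to $|x|^2+|u|^2$ in the singular flow boxes, and put $g_1:=q^\epsilon\exp(q^\epsilon)g_0$. In the boxes, $\Delta\log q\geq0$ and $\Delta q^\epsilon\geq c_\epsilon q^\epsilon$. Elsewhere, $\Delta(\epsilon\log q+q^\epsilon)=O(\epsilon)$. So for small $\epsilon>0$ the metric $g_1$ has curvature at most $-c$ on the leaves. The Ahlfors--Schwarz lemma gives hyperbolicity and $\omega\lesssim g_1\lesssim g_P$. The Schwarz lemma on the plaques of \eqref{e:boxes} gives $g_P\lesssim g$.
\end{proof}

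\begin{lemma}\label{L:closure}
The closure in $\P^2$ of every leaf $L\subset V$ contains $H$, and it contains the axis $\{x=0\}$ of each box $\B_{o_j}$.
\end{lemma}

\begin{proof}
The set $\overline L\setminus E$ is a union of leaves. If it meets the leaf $H\setminus E$, then $\overline L\supset H$. In that case $L$ has points with $xu\neq0$ in each $\B_{o_j}$, and the lemma follows.

Suppose that it does not. Then $L\cap\B_{o_j}\subset\{x=0\}$ for all $j$, and the rest of $L$ is bounded in $\C^2$. For a polynomial of degree at most $k$, tending to zero at infinity along these $d+1$ axes amounts to $(d+1)(k+1)$ linear conditions. For large $k$, some nonconstant polynomial $P$ satisfies them. Then $|P|$ attains its maximum on $\overline L\cap\C^2$ at a point $p$. The set $\overline L$ contains an invariant holomorphic disc through $p$: a plaque if $p\notin E$, and an axis of $\B_p$ otherwise. By the maximum principle $P$ is constant on this disc, contrary to (H2).
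\end{proof}

\subsection{Currents and Brownian motion}

For a $(1,1)$-form $\Theta$, define the function $\underline\Theta$ by $\Theta=\underline\Theta\,dA$ on the leaves. Thus $\underline{\ddc f}=\Delta f/2\pi$. The function $\uo$ is positive and bounded on $M$, and $\uo\approx|x|^2+|u|^2$ in the singular flow boxes.

A directed positive current on $V$ has the form $\Theta\mapsto\int\underline\Theta\,d\mu$ for a unique positive Radon measure $\mu$ on $V$. The current is $\ddc$-closed exactly when $\mu$ is \emph{harmonic}, that is, $\int\Delta f\,d\mu=0$ for all $f\in C_c^\infty(V)$. In a flow box it is then an integral of plaques weighted by positive harmonic functions, and the weights are constant if the current is closed \cite[\S2]{N3}. In particular, its support in $V$ is a union of leaves. A positive $\ddc$-closed $(1,1)$-current on $\C^2$ has finite Lelong numbers \cite{Sk}, so it does not charge points and is determined by its restriction to $V$.

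Let $X_t$ be the leafwise Brownian motion with generator $\Delta$. We write $\Pb_p$ and $\Eb_p$ for its law and expectation when $X_0=p$, and we abbreviate $\int f(X_t)\,dt$ to $\int f$. By bounded geometry its lifetime is infinite. For an open set $O$, the function $p\mapsto\Pb_p(X_1\in O)$ is lower semicontinuous, because $X$ locally solves a stochastic equation with smooth coefficients. This function is positive on every leaf that meets $O$. We use Dynkin's formula
\[
\Eb_pf(X_\varsigma)=f(p)+\Eb_p\int_0^\varsigma\Delta f
\]
for functions $f$ which are smooth along the leaf, with the usual localization of the stopping time $\varsigma$. For a closed leafwise $1$-form $\vartheta$, It\^o's formula and Doob's inequality give
\begin{equation}\label{e:Doob}
\Eb_p\sup_{t\leq\varsigma}\Big|\int_{X[0,t]}\vartheta\Big|\lesssim\Big(\Eb_p\int_0^\varsigma|\vartheta|^2\Big)^{1/2}+\Eb_p\int_0^\varsigma|\dv\vartheta| .
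\end{equation}
If $p=\phi(0)$ and $\varsigma_r$ is the time at which the lift of $X$ by $\phi$ leaves $r\D$, then
\begin{equation}\label{e:Nev}
\langle T_r,\Theta\rangle=2\pi\,\Eb_p\int_0^{\varsigma_r}\underline\Theta .
\end{equation}

We need the following case of Echeverr\'ia's theorem; see \cite{Ec} and \cite[Ch.~4, Theorem 9.17]{EK}.

\begin{theorem}\label{T:Ech}
Let $\mathcal A$ be an operator on a manifold which is locally a sum of squares of smooth vector fields plus a smooth vector field. Assume that its diffusion has infinite lifetime from every point. If a probability measure $\nu$ satisfies $\int\mathcal Af\,d\nu=0$ for all $f\in C_c^\infty$, then $\nu$ is stationary for this diffusion.
\end{theorem}

Here is our first use of the comparison principle.

\begin{lemma}\label{L:convex}
Let $\Pi\neq\C$ be a convex domain containing $0$, and let $a=\dist(0,\partial\Pi)$. Let $\zeta_t$ be a planar Brownian motion from $0$, with exit time $\varsigma$ from $\Pi$. Then
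\[
\Pb\Big(\sup_{t\leq\varsigma}|\zeta_t|\geq s\Big)\lesssim a/s,\qquad\Pb(\varsigma>t)\lesssim a/\sqrt t .
\]
\end{lemma}

\begin{proof}
Both probabilities increase with the domain, so we may take $\Pi=\{\Im\zeta>-a\}$. We may also assume $s\geq4a$. From any point of modulus $s$, the path exits at a point of modulus at least $s/2$ with probability at least $c$. From $0$, the Poisson kernel gives this event probability $O(a/s)$. This proves the first bound. The second is the reflection principle for $\Im\zeta_t$.
\end{proof}

\section{Geometry near the line at infinity}\label{S:geom}

\subsection{Coordinates}

Choose a smooth retraction of a neighborhood of $H$ onto $H$ which is given by $(x,u)\mapsto(x,0)$ for $|x|\leq5/2$ in the charts at the $o_j$. Through it, we regard functions on $H\setminus E$ as functions near $H$. Choose a smooth function $R\geq1$ on $\C^2$ such that $R-\frac12\log(1+\|z\|^2)$ is smooth on $\P^2$, and such that $R=-\log|u|$ for $|x|\leq2$ and $|u|$ small in these charts.

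Put $N:=\{R>R_0\}$, where $R_0$ will be fixed in Proposition \ref{P:barrier}. It is taken so large that the above choices are valid on $\overline N=\{R\geq R_0\}$, and that $\overline N$ avoids the charts of the affine singular points. We use the following notation on $\overline N$.
\begin{itemize}
\item $W$ is the complement of the $d+1$ regions $\{|x|<1\}$. These regions are the pages of the book, and $W$ is its binding.
\item $\Gamma$ is the union of the $d+1$ axes $\{x=0\}$. A leafwise path in $\overline N$ either stays in $\Gamma$ or avoids it.
\item $\sigma:=-\log|x|$ for $|x|\leq2$. We set $\sigma^+:=\sigma$ off $W$, $\sigma^+:=0$ on $W$, and $\varrho:=R+\sigma^+$.
\item $\chi_j(x)\in[0,1]$ is a smooth cut-off at $o_j$, equal to $1$ for $|x|\leq1$ and supported in $|x|<2$.
\item $\kappa$ is a smooth positive function on $H\setminus E$, equal to $|x|^{1/2}$ for $|x|\leq1$.
\end{itemize}
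Since $H$ is invariant, the leafwise derivatives of $R$ extend smoothly to $H\setminus E$. Moreover $\ddc R-\omega$ extends to an exact smooth form on $\P^2$. Hence
\begin{equation}\label{e:R}
|\nabla R|\lesssim1,\qquad|\nabla R|\gtrsim1\ \text{off }W,\qquad|\Delta R|\lesssim\one_W,\qquad\int_H\Delta R\,dA=2\pi .
\end{equation}

\subsection{Barriers}

Write $\lambda_j=a_j+ib_j$. The Camacho--Sad formula \cite{CS} gives $\sum\lambda_j=H^2=1$. The function
\[
\Phi(\alpha):=\sum_j|b_j|\cot(\alpha\theta_j)
\]
is strictly decreasing on $(0,1]$, and $\Phi(1/2)>0$. As $\cot\theta_j=-a_j/|b_j|$, we have $\Phi(1)=-1$. This proves the assertions made about \eqref{e:beta}.

\begin{proposition}\label{P:barrier}
If $R_0$ is large enough, there are smooth functions $v,f_+,f_-$ on $\overline N\setminus\Gamma$ such that
\[
v\approx R\varrho^{-1/2},\qquad\Delta v\leq-c\kappa\varrho^{-1/2},\qquad f_\pm\approx R\varrho^{\beta-1},\qquad\Delta f_+\leq0\leq\Delta f_- .
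\]
\end{proposition}

We extend these functions by $0$ on $\Gamma$, where $\kappa=0$ and $\varrho=\infty$.

\begin{proof}
Fix $\alpha\in[1/2,1)$. Near $o_j$, for $0<|x|\leq2$, put
\[
w_j:=R-a_j\sigma+i|b_j|\sigma .
\]
Along a leaf, $w_j$ is an affine function of $\zeta$ or of $\bar\zeta$, according to the sign of $b_j$. It identifies $\{\sigma>0,\ R>0\}$ with the sector $\{0<\arg w_j<\theta_j\}$. We have $|w_j|\approx\varrho$ and $R=|w_j|\sin(\theta_j-\arg w_j)/\sin\theta_j$. The functions
\[
F_j:=|w_j|^\alpha\,\frac{\sin\big(\alpha(\theta_j-\arg w_j)\big)}{\sin(\alpha\theta_j)},\qquad\Lambda_j:=\Re\,w_j^{\alpha-1}
\]
are harmonic on the leaves. Since $\theta_j<\pi$ and $(1-\alpha)\theta_j<\pi/2$, for large $R$ they satisfy
\begin{equation}\label{e:size}
F_j\approx R\varrho^{\alpha-1},\qquad\Lambda_j\approx\varrho^{\alpha-1},\qquad|\nabla\Lambda_j|\lesssim\varrho^{\alpha-2}.
\end{equation}
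Let $O_2$ denote a bound on a function and on its leafwise derivatives of order at most two. For bounded $\sigma$, Taylor's formula and homogeneity give
\begin{equation}\label{e:Taylor}
F_j=R^\alpha+c_j\sigma R^{\alpha-1}+O_2(R^{\alpha-2}),\qquad\Lambda_j=R^{\alpha-1}+O_2(R^{\alpha-2}),
\end{equation}
where $c_j:=-\alpha\big(a_j+|b_j|\cot(\alpha\theta_j)\big)$.

To glue the $F_j$, consider the function
\[
k:=\alpha\Delta R+\sum_jc_j\Delta(\chi_j\sigma)\qquad\text{on }H\setminus E .
\]
It vanishes where $|x|<1$. Since $\int_{H\setminus E}\Delta(\chi_j\sigma)\,dA=2\pi$ and $\sum a_j=1$, we get from \eqref{e:R}
\[
\int_Hk\,dA=2\pi\Big(\alpha+\sum_jc_j\Big)=-2\pi\alpha\Phi(\alpha).
\]
Put $m_\alpha:=\int_Hk\,dA\big/\int_H\kappa\,dA$. Then $m_{1/2}<0$ and $m_\beta=0$.

There is a bounded function $G$ on $H\setminus E$ with
\[
\Delta G=m_\alpha\kappa-k,\qquad|\nabla G|\lesssim\kappa .
\]
Indeed, write $G=G_0+4m_\alpha\sum\chi_j|x|^{1/2}$. Since $\Delta|x|^{1/2}=\frac14|x|^{1/2}$, the equation for $G_0$ has a right-hand side with compact support in $H\setminus E$ and integral zero. It thus has a solution which is smooth on the compact curve $H$, and then $|\nabla G_0|\lesssim|x|$ near each $o_j$.

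Now define
\[
\Lambda:=R^{\alpha-1}+\sum_j\chi_j(\Lambda_j-R^{\alpha-1}),\qquad f_\alpha:=R^\alpha+\sum_j\chi_j(F_j-R^\alpha)+G\Lambda .
\]
By \eqref{e:size}, $\Lambda\approx\varrho^{\alpha-1}$ and $f_\alpha\approx R\varrho^{\alpha-1}$ for large $R$. We claim that
\begin{equation}\label{e:Lap}
\Delta f_\alpha=\kappa\big(m_\alpha\Lambda+O(\varrho^{\alpha-2})\big).
\end{equation}
Where $|x|<1$ we have $f_\alpha=F_j+G\Lambda_j$, and $G$ depends only on $x$. Hence $\Delta f_\alpha=m_\alpha\kappa\Lambda_j+2\nabla G\cdot\nabla\Lambda_j$, which gives \eqref{e:Lap} there. On $W$, \eqref{e:Taylor} yields
\[
\Delta f_\alpha=R^{\alpha-1}\Big[\alpha\Delta R+\sum_jc_j\Delta(\chi_j\sigma)+\Delta G\Big]+O(R^{\alpha-2}).
\]
The bracket is smooth up to $H$, where it equals $m_\alpha\kappa$. So it is $m_\alpha\kappa+O(e^{-R})$. Since $\kappa\approx1$ on $W$, the claim follows.

Take $v:=f_{1/2}$ and $f_\pm:=f_\beta\pm v$. As $\beta-2<-1/2<\beta-1$, all the inequalities hold for large $R_0$.
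\end{proof}

\subsection{The holonomy cocycle}

Let $e^{-I_t}$ be the norm of the derivative of the holonomy along $X[0,t]$, for the metric induced by $g$ on the normal bundle. So large values of $I_t$ mean contraction. We have $I_t=\int_{X[0,t]}\vartheta$ for a smooth closed leafwise $1$-form $\vartheta$ on $M$. By bounded geometry, $\vartheta$ and $\dv\vartheta$ are bounded. As phase spaces are convex, a path that stays in a singular flow box and has displacement $\zeta_t$ in the phase space satisfies
\begin{equation}\label{e:Lip}
|I_t|\lesssim|\zeta_t| .
\end{equation}

\begin{lemma}\label{L:cocycle}
On $\overline N\setminus\Gamma$ we can write $\vartheta=dD+\vartheta'$ with
\[
D=|R-\sigma^+|+O(1),\qquad|\vartheta'|+|\dv\vartheta'|\lesssim e^{-R}\one_W .
\]
\end{lemma}

\begin{proof}
In the chart at $o_j$, the closed form $\Omega_j=du/u-\lambda_jdx/x$ defines $\Fc$ and is invariant under holonomy. The normal norm of a vector $\mathbf v$ is $|xu|\,\|Z\|^{-2}|\Omega_j(\mathbf v)|$. Hence $\vartheta=dD_j$ for $0<|x|\leq2$, where
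\[
D_j:=\log\frac{\|Z\|^2}{|xu|}=|R-\sigma|+O(1).
\]
The function $D_j-R$ is smooth up to $H\setminus E$. The form $\vartheta-dR$ is also smooth up to $H\setminus E$. On this punctured sphere it is closed, and it is exact near each puncture. It therefore equals $dD_*$ for a function $D_*$ on $H\setminus E$. After adding a constant to $D_j$, we have $D_*=D_j-R$ on $H\cap\{0<|x|\leq2\}$. Put
\[
D:=R+D_*+\sum_j\chi_j(D_j-R-D_*).
\]
Then $\vartheta':=\vartheta-dD$ vanishes off $W$. On $W$ it is smooth up to the leaf $H\setminus E$ and vanishes on that leaf. The estimate follows.
\end{proof}

\section{Brownian excursions: main estimates}\label{S:est}

Let $K\subset V$ be the compact set obtained by removing from $\C^2$ the set $N$ and the boxes $\B_o$ of the affine singular points. Let $\tau=\tau_0$ be the hitting time of $K$, and put
\[
\tau_{k+1}:=\inf\{t\geq\tau_k+1:\ X_t\in K\},\qquad\xi_s:=\inf\{t:\ R(X_t)\geq s\}.
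\]
Fix a smooth function $h\geq1$ on $V$, equal to $R$ on $N$ and to $2-\log\|(x,u)\|$ in the affine boxes. Since $\nabla h$ and $\Delta h$ are bounded, \eqref{e:Doob} gives
\begin{equation}\label{e:unit}
\Eb_p\,h(X_1)+\Eb_p\sup_{t\leq1}|I_t|\lesssim1\qquad\text{for }p\in K .
\end{equation}

We begin with upper bounds.

\begin{lemma}\label{L:upper}
For $p\in V$ and $s,t\geq1$:
\begin{enumerate}
\item $\Eb_p\int_0^\tau\min(\uo,e^{-R})\lesssim h(p)$;
\item $\Pb_p(\tau>t)\lesssim h(p)\,t^{-1/5}$;
\item $\Eb_p\int_0^\tau\uo\,\one_{\{R\leq s\}}\lesssim h(p)\,s^{1-\beta}$;
\item $\Pb_p(\inf_{t\leq\tau}I_t<-s)\lesssim h(p)/s$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is nothing to prove for $p\in K$. In an affine box, $\uo\approx\Delta(|x|^2+|u|^2)$, and Dynkin's formula gives (1) and (3). Since $\dist(0,\partial\Pi_p)\lesssim h(p)$, assertions (2) and (4) follow there from Lemma \ref{L:convex} and \eqref{e:Lip}. From now on $p\in N$.

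(1) By \eqref{e:R}, $\Delta e^{-R}\geq ce^{-R}-Ce^{-R}\one_W$. Also $e^{-R}\one_W\lesssim\kappa\varrho^{-1/2}$. Dynkin's formula, applied first to $v\geq0$ and then to $e^{-R}$, gives
\begin{equation}\label{e:occ}
\Eb_p\int_0^\tau\big(\kappa\varrho^{-1/2}+e^{-R}\big)\lesssim R(p)^{1/2}.
\end{equation}

(2) Put $s=t^{2/5}$ and $\varsigma=\tau\wedge\xi_s\wedge t$. We may assume $s\geq R(p)$. By \eqref{e:occ}, $\Eb_p\int_0^\varsigma\one_W\lesssim(sR(p))^{1/2}$. On $\overline N\cap\{R\leq s\}$ we have $\Delta R\lesssim\one_W$ and $\Delta(R^2)\geq c-Cs\one_W$. Hence $\Eb_pR(X_\varsigma)\lesssim(sR(p))^{1/2}$ and $\Eb_p\,\varsigma\lesssim s^2$. By Markov's inequality,
\[
\Pb_p(\tau>t)\lesssim(R(p)/s)^{1/2}+s^2/t\lesssim R(p)\,t^{-1/5}.
\]

(3) On $N$ we have $\uo\lesssim e^{-R}+\kappa\one_{\{\sigma^+\leq R\}}$. The first term is covered by \eqref{e:occ}. For the second, let
\[
A_k:=\overline N\cap\{2^k\leq R\leq2^{k+1},\ \sigma^+\leq R\}.
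\]
The function $f_+$ is nonnegative and superharmonic, and $f_+\approx2^{k\beta}$ on $A_k$. So the path hits $A_k$ before $\tau$ with probability $\lesssim R(p)2^{-k\beta}$. From a point of $A_k$, the expectation of $\int_0^\tau\kappa\one_{A_k}$ is $\lesssim2^k$, by \eqref{e:occ}. It remains to sum over $2^k\leq s$.

(4) For $p\in\Gamma$ we argue as in an affine box. For $p\notin\Gamma$, Lemma \ref{L:cocycle}, \eqref{e:Doob} and \eqref{e:occ} give
\begin{equation}\label{e:ID}
I_t=D(X_t)-D(p)+J_t\quad(t\leq\tau),\qquad\Eb_p\sup_{t\leq\tau}|J_t|\lesssim R(p).
\end{equation}
So it suffices to bound the probability that $D$ drops by $s/2$ before $\tau$. We may assume that $s/R(p)$ is large. Since $D$ is bounded below, such a drop is possible only if $p$ lies in some $\B_{o_j}$ with $\sigma(p)\geq s/4$. The path must then either leave this box through $\{\sigma=0\}$, or change $D$ by $s/2$ inside it. In both cases it moves a distance $\gtrsim s$ in $\Pi_p$ before leaving $\Pi_p$. As $\dist(0,\partial\Pi_p)\lesssim R(p)$, Lemma \ref{L:convex} applies.
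\end{proof}

By (2), all the times $\tau_k$ are almost surely finite. We turn to lower bounds.

\begin{lemma}\label{L:lower}
There is an open set $O\Subset N\setminus\Gamma$ such that $\inf_{p\in K}\Pb_p(X_1\in O)>0$, and such that for $p\in O$ and large $s$,
\[
\Pb_p(\xi_s<\tau)\gtrsim s^{-\beta},\qquad\Pb_p\big(\sigma^+(X_\tau)\geq s\big)\gtrsim s^{-\beta}.
\]
\end{lemma}

\begin{proof}
We have $f_-\lesssim R^\beta$. Fix $C_0>\sup_{R=R_0}f_-$. By Lemma \ref{L:closure}, every affine leaf meets the open set $\{f_->C_0+1\}$. By lower semicontinuity and the compactness of $K$, a large relatively compact open subset $O$ of this set has the first property. For $p\in O$, the subharmonicity of $f_-$ gives
\[
C_0+1\leq\Eb_pf_-(X_{\tau\wedge\xi_s})\leq C_0+Cs^\beta\,\Pb_p(\xi_s<\tau).
\]
This is the first estimate. For the second, it now suffices to find $\epsilon,c>0$ such that
\begin{equation}\label{e:exit}
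\Pb_q\big(\sigma^+(X_\tau)\geq\epsilon s/4\big)\geq c\qquad\text{if }q\notin\Gamma\text{ and }R(q)=s\text{ is large}.
\end{equation}

On $H\setminus E$ put $S:=-\sum_j\log\dist(\cdot,o_j)$, using the chordal distance normalized to have diameter $1$. Then $S\geq0$, $S=\sigma^++O(1)$ and $\Delta S>0$, and $|\nabla S|\to1$ at the punctures. On $\{|R-s|\leq s/2\}$ we therefore have, for large $s$,
\[
\Delta(S^2+sS)\geq2|\nabla S|^2+s\Delta S\gtrsim1+s\one_W,\qquad\Delta\big((R-s)^2\big)\lesssim1+s\one_W .
\]
So $Q:=A(S^2+sS)-(R-s)^2$ is subharmonic there, for a constant $A\geq1$ independent of $s$. Put $\epsilon:=1/(16A)$.

Suppose $S(q)<\epsilon s$, and stop the path when it leaves $\{|R-s|<s/2,\ S<\epsilon s\}$. At the exit point $Q\leq s^2/8$, and $Q\leq-s^2/8$ if $|R-s|=s/2$. Since $Q(q)\geq0$, the path exits through $\{S=\epsilon s\}$ with probability at least $1/2$. Thus, whatever the value of $S(q)$, with probability at least $1/2$ the path reaches before $\tau$ a point where $\sigma\geq\epsilon s/2$ and $R\leq3s/2$.

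From that point on, and while the path stays in its page, $(\sigma,R)$ is the image of a planar Brownian motion under an invertible affine map, because $b_j\neq0$. For such a process, the probability that $R$ decreases by $3s/2$ before $\sigma$ decreases by $\epsilon s/4$ is positive. By scaling it does not depend on $s$. This proves \eqref{e:exit}.
\end{proof}

\begin{proposition}\label{P:cycle}
Uniformly in $p\in K$, for large $s$,
\begin{gather}
\Pb_p(\tau_1>s)\lesssim s^{-1/5},\qquad\Pb_p\Big(\inf_{t\leq\tau_1}I_t<-s\Big)\lesssim s^{-1},\qquad\Pb_p(I_{\tau_1}\geq s)\gtrsim s^{-\beta},\label{e:tails}\\
\Eb_p\int_0^{\tau_1}\min(\uo,e^{-R})\lesssim1,\qquad\Eb_p\int_0^{\tau_1}\uo\,\one_{\{R\leq s\}}\approx s^{1-\beta}.\label{e:cycle}
\end{gather}
\end{proposition}

\begin{proof}
The upper bounds follow from Lemma \ref{L:upper}, \eqref{e:unit} and the Markov property at time $1$.

By Lemma \ref{L:lower}, with probability $\gtrsim s^{-\beta}$ we have both $X_1\in O$ and $\sigma^+(X_{\tau_1})\geq3s$. On this event $D(X_{\tau_1})-D(X_1)\geq2s$. By \eqref{e:unit} and \eqref{e:ID}, the probability that $X_1\in O$ and that $I_{\tau_1}$ differs from $D(X_{\tau_1})-D(X_1)$ by more than $s$ is $O(1/s)$. As $\beta<1$, the last estimate in \eqref{e:tails} follows.

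Finally, $\Delta R\lesssim\uo$. For $q\in O$, Lemma \ref{L:lower} and Dynkin's formula give
\[
s^{1-\beta}\lesssim\Eb_qR(X_{\tau\wedge\xi_s})\lesssim1+\Eb_q\int_0^\tau\uo\,\one_{\{R\leq s\}} .
\]
This yields the lower bound in \eqref{e:cycle}.
\end{proof}

\begin{proposition}\label{P:contraction}
For every $p\in V$, almost surely $I_t\geq t^{1/8}$ for all large $t$.
\end{proposition}

\begin{proof}
Fix $1<a'<a<b<1/\beta$, and put $d_k:=I_{\tau_k}-\min_{[\tau_k,\tau_{k+1}]}I\geq0$. By \eqref{e:tails}, $\Eb_p\,d_k^{1/a'}\lesssim1$. The subadditivity of $t\mapsto t^{1/a'}$ gives
\[
\Pb_p(d_0+\dots+d_n>n^a)\lesssim n^{1-a/a'}.
\]
By the Borel--Cantelli lemma along the powers of $2$, almost surely $d_0+\dots+d_n=O(n^a)$. On the other hand, \eqref{e:tails} and the strong Markov property give
\[
\Pb_p\Big(\max_{k<n}(I_{\tau_{k+1}}-I_{\tau_k})<n^b\Big)\leq(1-cn^{-b\beta})^n,
\]
which is summable. So almost surely, for large $n$ and $t\in[\tau_n,\tau_{n+1}]$,
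\[
I_t\geq I_{\tau_0}+n^b-(d_0+\dots+d_n)\geq n .
\]
The first estimate in \eqref{e:tails} shows that $\tau_{k+1}-\tau_k\leq k^6$ for large $k$, almost surely. Thus $\tau_{n+1}=O(n^7)$, and the result follows.
\end{proof}

\section{Proof of the Main Theorem}\label{S:main}

The first step turns the contraction of the holonomy into a coupling of paths on nearby leaves.

\begin{lemma}\label{L:coupling}
Let $p\in V$ and $\epsilon>0$. For $q$ close enough to $p$, there are on one probability space leafwise Brownian motions $X$ from $p$ and $X'$ from $q$, and an absolutely continuous time change $t\mapsto t'$, such that with probability at least $1-\epsilon$,
\[
\dist_g(X_t,X'_{t'})\to0\qquad\text{and}\qquad dt'/dt\to1\qquad\text{as }t\to\infty .
\]
\end{lemma}

\begin{proof}
Put $t_0=0$ and $p_k=X_{t_k}$. After time $t_k$ write $X_t=\Psi_{p_k}(\zeta_t,0)$, and let $t_{k+1}$ be the first time at which $|\zeta_t|=1/4$. The change of chart from $\Psi_{p_k}$ to $\Psi_{p_{k+1}}$ is defined on a ball of uniform radius about $(\zeta_{t_{k+1}},0)$. Let $\gamma_k$ be its transverse component. Bounded geometry and Cauchy's estimates give
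\begin{equation}\label{e:dist}
|\gamma_k(y)|\leq|\gamma_k'(0)y|\,(1+C|y|)\quad\text{for }|y|\leq c,\qquad\prod_{i<k}|\gamma_i'(0)|\approx e^{-I_{t_k}} .
\end{equation}
Each step lasts at least a fixed time with conditional probability at least $1/2$. So almost surely $t_k\geq ck$ for large $k$. By Proposition \ref{P:contraction}, we can choose $B\geq1$ such that the event
\[
\mathcal E:=\Big\{\prod_{i<k}|\gamma_i'(0)|\leq B(k+1)^{-4}\ \text{for all }k\geq0\Big\}
\]
has probability at least $1-\epsilon/2$.

Let $q=\Psi_p(\eta_0,y_0)$ with $|\eta_0|,|y_0|\leq\delta$. Put $\delta_k:=C_1B\delta(k+1)^{-4}$, where $C_1$ is a large constant and $\delta$ is then chosen small. We build a path $Y$ from $q$ step by step. Suppose that $Y_{t_k}=\Psi_{p_k}(\eta_k,y_k)$ with
\begin{equation}\label{e:close}
|\eta_k|,\ |y_k|\leq\delta_k .
\end{equation}
On $[t_k,t_{k+1}]$ set $Y_t:=\Psi_{p_k}(\zeta'_t,y_k)$. Here $\zeta'_t$ is the reflection of $\zeta_t$ in the perpendicular bisector of $[0,\eta_k]$ until $\zeta_t$ hits this line, and $\zeta'_t=\zeta_t$ afterwards. If $\eta_k=0$, we take $\zeta'_t=\zeta_t$ at once.

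We declare failure as soon as \eqref{e:close} is violated, or $|\zeta_t|$ reaches $\delta_k^{1/2}$ before the bisector is hit. After a failure, $Y$ continues as an independent leafwise Brownian motion. In each step $\zeta'_t$ is a conformal martingale with the same quadratic variation as $\zeta_t$. By conformal invariance, $Y_t=X'_{t'}$ for a leafwise Brownian motion $X'$ from $q$. Before a failure, $dt'/dt$ is the ratio of the conformal factors of $g$ in the chart at $Y_t$ and at $X_t$.

By Lemma \ref{L:convex}, a failure of the second kind has total probability at most $C\sum_k\delta_k^{1/2}$. This is less than $\epsilon/2$ for small $\delta$. A failure of the first kind cannot occur on $\mathcal E$. Indeed, if the steps before $k\geq1$ have succeeded, then \eqref{e:dist} gives
\[
|y_k|\leq B\delta(k+1)^{-4}\prod_{i<k}(1+C\delta_i)\leq2B\delta(k+1)^{-4}.
\]
Moreover $|\eta_k|\lesssim|y_{k-1}|$, because $\zeta'=\zeta$ at the end of step $k-1$. So \eqref{e:close} holds if $C_1$ is large.

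When there is no failure, both $\dist_g(X_t,Y_t)$ and $|dt'/dt-1|$ are $O(\delta_k^{1/2})$ on $[t_k,t_{k+1}]$.
\end{proof}

Fix a smooth function $\psi$ with compact support in $V$, such that $0\leq\psi\leq1$ and $\psi=1$ near $K$. Then
\begin{equation}\label{e:psi}
\Eb_p\int_0^1\psi\geq c\qquad\text{for }p\in K .
\end{equation}

\begin{proposition}\label{P:ratio}
For each real $f\in C_c(V)$ there is a number $c(f)$ such that, for every $p\in V$,
\[
F:=\limsup_{t\to\infty}\frac{\int_0^tf}{\int_0^t\psi}=c(f)\qquad\Pb_p\text{-almost surely}.
\]
Every harmonic measure $\mu$ on $V$ satisfies $\int f\,d\mu=c(f)\int\psi\,d\mu$.
\end{proposition}

\begin{proof}
Let $K'\subset V$ be a compact neighborhood of the supports of $f$ and $\psi$. By Lemma \ref{L:upper}(1) and the strong Markov property, $\Eb_p\int_0^\tau\one_{K'}\leq C$ for all $p\in V$. The Markov property then bounds the second moment of this integral by $2C^2$. By the law of large numbers for martingales and \eqref{e:psi}, almost surely $\int_0^{\tau_n}\one_{K'}\leq Cn$ and $\int_0^{\tau_n}\psi\geq cn$ for large $n$. Hence, almost surely,
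\begin{equation}\label{e:LLN}
\int_0^\infty\psi=\infty,\qquad\limsup_{t\to\infty}\frac{\int_0^t\one_{K'}}{\int_0^t\psi}\leq C,
\end{equation}
with $C$ independent of $p$. So $F$ is bounded and invariant under the time shift. Put $U(p):=\Eb_pF$.

On the event described in Lemma \ref{L:coupling}, the integrals of $f$ along $X[0,t]$ and along $X'[0,t']$ differ by $o(\int_0^t\one_{K'})$. The same holds for $\psi$. By \eqref{e:LLN}, $F(X)=F(X')$ on this event. Therefore $U$ is continuous on $V$.

Since $U(p)=\Eb_pU(X_\tau)$, the function $U$ attains its maximum over $V$ at a point of $K$. Since $U(p)=\Eb_pU(X_1)$, it equals this maximum on the leaf of that point, and hence on its closure in $V$. The same is true of the minimum. By Lemma \ref{L:closure} these two closures meet in $V$, so $U$ is a constant $c(f)$. The martingale $U(X_t)$ converges almost surely to $F$, which proves the first assertion.

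Let $\mu\neq0$ be harmonic. Choose a smooth function $\rho>0$ on $V$ such that $\rho\mu$ is a probability measure. The diffusion $X^\rho$ generated by $\rho^{-1}\Delta$ is $X$ run with the clock $\int_0^t\rho$. By \eqref{e:LLN} its lifetime is infinite. By Theorem \ref{T:Ech}, $\rho\mu$ is stationary for $X^\rho$. Birkhoff's theorem shows that the time averages of $f/\rho$ and $\psi/\rho$ along the stationary process converge almost surely. Their limits $f^*$ and $\psi^*$ have means $\int f\,d\mu$ and $\int\psi\,d\mu$. Where $\psi^*>0$, the first assertion gives $f^*=c(f)\psi^*$. Where $\psi^*=0$, we have $f^*=0$ by \eqref{e:LLN}. It remains to take expectations.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:main}]
Proposition \ref{P:ratio} gives the uniqueness. We prove existence and convergence together. Fix $p\in V$. For a finite stopping time $\varsigma$, put
\[
n(\varsigma):=\Eb_p\,\#\{k\geq0:\tau_k<\varsigma\},\qquad m_\varsigma:=\Eb_p\int_0^\varsigma\psi,\qquad\langle T_\varsigma,\Theta\rangle:=\Eb_p\int_0^\varsigma\underline\Theta .
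\]
Cut the path at the times $\tau_k$. Lemma \ref{L:upper} and \eqref{e:cycle} give, for $s\geq1$,
\begin{equation}\label{e:mass}
\Eb_p\int_0^\varsigma\min(\uo,e^{-R})\lesssim n(\varsigma)+h(p),\qquad\int_{R\leq s}T_\varsigma\wedge\omega\lesssim\big(n(\varsigma)+h(p)\big)s^{1-\beta}.
\end{equation}
The intervals $(\tau_k,\tau_k+1)$ with $\tau_k<\varsigma$ are disjoint and lie in $[0,\varsigma+1]$. So \eqref{e:psi} gives $m_\varsigma\geq c\,n(\varsigma)-1$. Thus $m_\varsigma\approx n(\varsigma)$ when $n(\varsigma)$ is large. When $n(\varsigma)<\infty$, Dynkin's formula also gives
\begin{equation}\label{e:ddc}
|\langle T_\varsigma,\ddc f\rangle|\leq\|f\|_\infty\qquad\text{for }f\in C_c^\infty(\C^2).
\end{equation}

Consider a sequence of stopping times for which $n(\varsigma)$ is finite and tends to infinity. The currents $T_\varsigma/m_\varsigma$ have locally bounded mass in $\C^2$. Each limit is positive, directed and $\ddc$-closed, and its measure $\mu$ satisfies $\int\psi\,d\mu=1$. By uniqueness there is only one such current $T$, and
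\begin{equation}\label{e:conv}
T_\varsigma/m_\varsigma\to T\qquad\text{as }n(\varsigma)\to\infty .
\end{equation}
For the times $\varsigma_r$ in \eqref{e:Nev} we have $n(\varsigma_r)\leq\Eb_p\,\varsigma_r+1<\infty$. Moreover $n(\varsigma_r)\to\infty$, because $\varsigma_r$ increases to infinity. This proves (2), with $m(r):=2\pi m_{\varsigma_r}$.

Suppose that $T$ is closed. It then induces a finite holonomy invariant measure on the transversal $\{u=1/2,\ |x|<1\}$ in $\B_{o_0}$. The holonomy around the axis $\{x=0\}$, suitably oriented, is a linear contraction. So this measure is carried by $x=0$. But the support of $T$ contains a leaf. By Lemma \ref{L:closure} this leaf has points with $xu\neq0$ in $\B_{o_0}$, and so it meets the transversal away from $x=0$. This is a contradiction.

Finally, suppose that $T$ charges a leaf $L$. Then $\one_L\mu$ is harmonic, so it equals $\mu$ by uniqueness. Hence $\mu$ has a positive harmonic density on $L$. As in the proof of Proposition \ref{P:ratio}, a time change of the Brownian motion on $L$ has a stationary probability measure. By Poincar\'e's recurrence theorem, $L$ is a recurrent surface. The density is therefore constant, so $T$ is closed on $V$, which we have just excluded.
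\end{proof}

\section{Proof of the quantitative results and concluding remarks}\label{S:other}

\begin{proof}[Proof of Theorem \ref{T:growth}]
(1) Take $p\in K$ and $\varsigma=\tau_n$, so that $n(\varsigma)=n$. By \eqref{e:cycle}, for large $s$ the mass of $T_\varsigma/m_\varsigma$ on $\{R\leq s\}$ is $\approx s^{1-\beta}$, uniformly for large $n$. Let $n\to\infty$ in \eqref{e:conv}, and recall that $R=\log\|z\|+O(1)$ at infinity.

(2) Let $p=\phi(0)$; constants may now depend on $p$. Let $\widetilde X$ be the lift of $X$ to $\D$. The Laplacian of $\log\|\phi'\|_g$ is minus the curvature of the leaf. This curvature is bounded and vanishes in the singular flow boxes, so it is $O(\uo)$. By Lemma \ref{L:Poincare}, $\log\|\phi'(\zeta)\|_g\geq\ell(|\zeta|)-C$. We also have $\Delta R\lesssim\uo$. Hence, for every stopping time $\varsigma\leq\varsigma_r$,
\begin{equation}\label{e:Jensen}
\Eb_p\big[\ell(|\widetilde X_\varsigma|)+R(X_\varsigma)\big]\lesssim1+\Eb_p\int_0^\varsigma\uo .
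\end{equation}
With $\varsigma=\varsigma_r$, this gives $\|T_r\|\gtrsim\ell(r)$ for $r$ near $1$. The reverse inequality follows from $\omega\lesssim g_P$.

Since $m(r)\approx n(\varsigma_r)$, it remains to prove that $n(\varsigma_r)\approx s^\beta$, where $s:=\ell(r)$.

For the lower bound take $\varsigma=\varsigma_r\wedge\xi_s\wedge\tau_n$. By \eqref{e:Jensen} and \eqref{e:mass},
\[
s\,\Pb_p(\varsigma<\tau_n)\lesssim(n+1)s^{1-\beta}.
\]
If $n=\lfloor\epsilon s^\beta\rfloor$ with $\epsilon$ small and $s$ large, then $\Pb_p(\tau_n\leq\varsigma_r)\geq1/2$. So $n(\varsigma_r)\geq n/2$.

For the upper bound let $f:=\max(f_--C_0,0)$ on $N$, with $C_0$ as in Lemma \ref{L:lower}, and let $f:=0$ on $V\setminus N$. This function is subharmonic on every leaf. It vanishes on $K$, is at least $1$ on $O$, and is $\lesssim R^\beta$. The submartingale $f(X_{t\wedge(\varsigma_r+1)})$ is uniformly integrable, since the path stays in a compact set until $\varsigma_r$. It gains at least $c$ in conditional mean on each interval $[\tau_k,\tau_k+1]$ with $\tau_k<\varsigma_r$. By Jensen's inequality and \eqref{e:Jensen},
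\[
c\,n(\varsigma_r)\leq\Eb_pf(X_{\varsigma_r+1})\lesssim\big(\Eb_pR(X_{\varsigma_r})+C\big)^\beta\lesssim(1+\|T_r\|)^\beta\lesssim s^\beta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:speed}]
Put $a:=\int_H\Theta$. Solve $\Theta-a\omega=\ddc f$ on the curve $H$, and extend $f$ smoothly to $\P^2$. The form $\Theta':=\Theta-a\omega-\ddc f$ restricts to zero on $H$. The function $\underline{\Theta'}$ is smooth on $\P^2$, since in a singular flow box it is a constant multiple of $\Theta'(Z,\overline Z)$. It vanishes on $H$, so $|\underline{\Theta'}|\lesssim\min(\uo,e^{-R})$. By \eqref{e:mass} and Theorem \ref{T:growth}, $\langle T_r,\Theta'\rangle=O(\ell(r)^\beta)$. Also $\langle T_r,\ddc f\rangle=O(1)$ by Dynkin's formula. Dividing by $\|T_r\|\approx\ell(r)$ gives the estimate.

For $\Theta=\psi\omega$ we have $\int_H\Theta=0$ and $\langle T_r,\Theta\rangle\approx m(r)$. This gives the last assertion.
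\end{proof}

\begin{proof}[Proof of Corollary \ref{C:generic}]
The support of $T$ contains a leaf, and for almost every vector field all affine leaves are dense.
\end{proof}

We end with a remark and two questions.

\begin{remark}
Let $\mu$ be the measure of $T$. Proposition \ref{P:ratio}, applied to $f$ and $-f$, gives a ratio ergodic theorem from \emph{every} starting point in $V$: almost surely,
\[
\frac{\int_0^tf}{\int_0^t\psi}\to\frac{\int f\,d\mu}{\int\psi\,d\mu}.
\]
Also, since $T$ has infinite mass, every directed positive $\ddc$-closed current on $\P^2$ vanishes on $\C^2$. So we recover the uniqueness theorem of \cite{DS} when the invariant curve is a line.

Theorem \ref{T:growth} gives orders of magnitude only, and we do not know whether $m(r)/\ell(r)^\beta$ converges. We also do not know how to describe the directed positive $\ddc$-closed currents of a generic polynomial vector field on $\C^n$ for $n\geq3$. Our barriers rely on the fact that the divisor at infinity, minus the singular points, is a single leaf.
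\end{remark}

\end{document}
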